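\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\HK}{\mathcal Z}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\be}{\mathbf e}
\newcommand{\bx}{\mathbf x}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
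\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\ini}{in}

\begin{document}
\title[Phase factors and the complexity of polynomial averages]{An exact criterion for phase factors and the complexity of polynomial ergodic averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study averages of commuting transformations along polynomials $p_1,\dots,p_\ell$, over the integers and over the primes. Liu recently gave a rank condition under which phase factors are characteristic. We show that they are characteristic if and only if the products $p_i(t)p_i(u)$ are linearly independent, and in that case we give a formula for the optimal order at every coordinate. This determines the optimal orders for all pairwise independent triples. For every pairwise independent family, the Host--Kra order is bounded in terms of $\ell$ alone.

For a single transformation we give a formula for the optimal Host--Kra orders of every family, and prove that they are at most $\ell-1$. We also exhibit nine polynomials whose Host--Kra complexity exceeds their Weyl complexity. The last two results settle two conjectures going back to Bergelson, Leibman and Lesigne, the first positively and the second negatively.
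\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and main questions}
Let $T_1,\dots,T_\ell$ be commuting invertible measure-preserving transformations of a standard probability space $(X,\mu)$. Let $p_1,\dots,p_\ell\in\Z[t]$ be nonzero with $p_i(0)=0$. We consider
\begin{equation}\label{eq:av}
\frac1N\sum_{n\le N}\prod_{i=1}^\ell T_i^{p_i(n)}f_i
\qquad\text{and}\qquad
\frac1{\pi(N)}\sum_{\substack{n\le N\\ n\text{ prime}}}\prod_{i=1}^\ell T_i^{p_i(n)}f_i,
\qquad f_i\in L^\infty(\mu).
\end{equation}
A factor $\mathcal F(T_j)$ is \emph{characteristic at $j$} if, in every system, the average tends to zero in $L^2$ whenever $\E(f_j\mid\mathcal F(T_j))=0$. Each of our results holds for each of the two averages.

Two scales of factors are relevant. The Host--Kra factor $\HK_d(T)$ \cite{HK05,Zie} corresponds to the seminorm $U^{d+1}(T)$. The phase factor $\W_d(T)\subseteq\HK_d(T)$ of \cite{Liu} is generated by the unimodular functions $\phi$ with $\Delta_{T^q}^{d+1}\phi=1$ for some $q\ge1$, where $\Delta_T\phi=T\phi\cdot\overline\phi$. By convention, $\HK_0(T)$ and $\W_0(T)$ both denote the rational Kronecker factor. The \emph{optimal order} $d_j$ is the least $d$ for which $\HK_d(T_j)$ is characteristic at $j$.

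Extending \cite{CFH}, Frantzikinakis and Kuca \cite{FK} proved that $d_j$ is finite for pairwise linearly independent polynomials, with a bound depending on $\ell$ and the degrees. They also showed that $d_j=0$ for linearly independent polynomials. Liu \cite[Theorem~A]{Liu} proved that phase factors are characteristic if
\begin{equation}\label{eq:rank}
|J|<2\dim\spn\{p_i:i\in J\}\qquad\text{for all nonempty }J\subseteq\{1,\dots,\ell\},
\end{equation}
again with an order depending on the degrees. Answering a question of Kuca \cite[Problem~36]{Ku26}, Liu also found the optimal orders $4,2,2$ for the family $t,t^2,t^2+t$ \cite[Theorem~B]{Liu}. It remains to ask exactly when phase factors are characteristic, what the optimal orders are, and whether the dependence on the degrees is needed.

For $T_1=\dots=T_\ell$ and distinct polynomials, the question of optimal orders is older. The least order that works at every coordinate for totally ergodic systems is the \emph{Host--Kra complexity} of the family. Its analogue for unipotent affine maps of tori is the \emph{Weyl complexity}. Two conjectures going back to Bergelson, Leibman and Lesigne \cite{BLL} assert that the Host--Kra complexity is at most $\ell-1$, and that it equals the Weyl complexity; see \cite[Conjecture~1.9]{Ku23} and \cite[Problem~33]{Ku26}. The closest earlier results are those of Frantzikinakis \cite{Fra} for three polynomials and of Kuca \cite{Ku23}, who proved both conjectures for homogeneous progressions.

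\subsection{Phase factors and square independence}
We call the family \emph{square independent} if the polynomials $p_i(t)p_i(u)\in\Q[t,u]$ are linearly independent. This is the analogue of the Gowers--Wolf condition for linear forms \cite{GW}. Let $\be_1,\dots,\be_\ell$ be the standard basis of $\R^\ell$. Let $\alpha_j$ be the largest degree of $R_j$ in its $j$th variable, over all polynomial identities
\begin{equation}\label{eq:arityone}
R_0(x)+\sum_{i=1}^\ell R_i(x+p_i(t)\be_i)=0,\qquad x\in\R^\ell,\ t\in\R.
\end{equation}

\begin{thmx}\label{A}
The following are equivalent.
\begin{enumerate}[(i)]
\item The family $p_1,\dots,p_\ell$ is square independent.
\item There is $s$ such that $\W_s(T_j)$ is characteristic at $j$ for every $j$.
\end{enumerate}
When they hold, $\W_d(T_j)$ is characteristic at $j$ if and only if $d\ge\alpha_j$, and the same is true of $\HK_d(T_j)$. Moreover, $\alpha_j$ is bounded in terms of $\ell$ alone.
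\end{thmx}

Condition \eqref{eq:rank} allows at most $2k-1$ polynomials in a space of dimension $k$. Theorem~\ref{A} allows $k(k+1)/2$, for example all $t^a$ with $1\le a\le k$ together with all $t^a+t^b$ with $1\le a<b\le k$. For three polynomials the formula gives a complete list.

\begin{corx}\label{B}
Let $p_1,p_2,p_3$ be pairwise independent, with span $V$. The optimal orders, both for phase factors and for Host--Kra factors, are:
\begin{enumerate}[(i)]
\item $0,0,0$ if $\dim V=3$;
\item $1,1,1$ if $\dim V=2$ and $V$ is not of the form $\spn\{q,q^2\}$;
\item $4,2,2$ if $V=\spn\{q,q^2\}$ and, after reordering, $p_1$ is a multiple of $q$;
\item $4,4,4$ if $V=\spn\{q,q^2\}$ and no $p_i$ is a multiple of $q$.
\end{enumerate}
\end{corx}

\subsection{Optimal orders for general families}
In general we need identities with several independent copies of $x$ and $t$. We treat two settings together.
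\begin{enumerate}
\item[(C)] The $T_i$ are arbitrary commuting transformations. Here $m=\ell$ and $\be_i\in\R^m$ is the standard basis.
\item[(S)] The $T_i$ are all equal. Here $m=1$ and $\be_i=1$ for all $i$.
\end{enumerate}
Put $p_0=0$ and $\be_0=0$. For $\bx=(x_1,\dots,x_r)\in(\R^m)^r$ and $\bt\in\R^r$, write
\[
\bx\oplus_i\bt=(x_1+p_i(t_1)\be_i,\dots,x_r+p_i(t_r)\be_i).
\]
A \emph{relation} and a \emph{weak relation} of \emph{arity} $r\ge1$ are tuples of real polynomials on $(\R^m)^r$ satisfying, respectively,
\begin{equation}\label{eq:rel}
\sum_{i=0}^\ell R_i(\bx\oplus_i\bt)=0,
\qquad\qquad
\sum_{i=1}^\ell p_i'(t_1)\cdots p_i'(t_r)\,Q_i(\bx\oplus_i\bt)=0.
\end{equation}
Let $\deg_jR$ be the total degree of $R(x_1+u_1\be_j,\dots,x_r+u_r\be_j)$ in $u_1,\dots,u_r$. Define
\[
\rho_j=\sup\deg_jR_j,\qquad \rho_j^*=\sup\,(r+\deg_jQ_j).
\]
The first supremum is over relations with $R_j\ne0$ and the second over weak relations with $Q_j\neq0$, of all arities. An empty supremum is $0$.

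\begin{thmx}\label{C}
For every $\ell$ there is $s(\ell)$ such that, in setting \textup{(C)}, every pairwise independent family satisfies
$\rho_j\le d_j\le\rho_j^*\le s(\ell)$ for all $j$.
\end{thmx}

\begin{thmx}\label{D}
In setting \textup{(S)}, every family of distinct polynomials satisfies $d_j=\rho_j\le\ell-1$ for all $j$. The order $d_j$ is already needed for totally ergodic nilsystems.
\end{thmx}

The bound is attained by $t,2t,\dots,\ell t$. By \cite[Theorem~1.18]{Ku23}, the Weyl complexity is the largest degree in a relation of arity one in setting (S). Higher arity can give more.

\begin{thmx}\label{E}
The nine polynomials
\[
\pm t,\qquad \pm2t,\qquad t^{25}+kt+2k^2t^2+(5k-2k^3)t^3\quad(-2\le k\le2)
\]
have Weyl complexity $3$ and Host--Kra complexity at least $4$.
\end{thmx}

Theorem~\ref{C} falls short of an exact answer in two ways. For families that are not square independent, we do not know whether $d_j=\rho_j$ in setting (C). Also, our value of $s(\ell)$ is very large, and we make no claim that it is optimal.

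\subsection{Outline of the proofs}
Following \cite{Liu}, we use \cite{FK} and \cite{JM} to pass to bundles of nilsystems, and we study the joint orbit of each point. We compute the Lie algebra $\h$ governing this orbit from logarithmic derivatives. Related descriptions for one transformation are due to Leibman \cite{Lei10}. An interpolation lemma along return times, which extends the idea of \cite[Proposition~4.4]{Liu}, then turns each linear functional vanishing on $\h$ into weak relations. Conversely, each relation produces a nonzero average on a nilmanifold of unitriangular matrices. What remains is algebra. We obtain $s(\ell)$ from an effective Nullstellensatz, and $\ell-1$ from an induction on leading terms as $t\to\infty$.

\subsection{Organization}
Section~\ref{s:prelim} collects the results we quote. Section~\ref{s:upper} bounds orders by degrees of relations, and Section~\ref{s:deg} bounds those degrees. Section~\ref{s:lower} gives the lower bounds and proves Theorems~\ref{A}, \ref{C} and~\ref{D} over the integers. Section~\ref{s:primes} treats the primes. Section~\ref{s:ex} proves Corollary~\ref{B} and Theorem~\ref{E}.

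\section{Preliminaries}\label{s:prelim}
We write $e(t)=e^{2\pi it}$ and $T^{\bn}=T_1^{n_1}\cdots T_\ell^{n_\ell}$. Null sets are discarded so that our identities hold along whole orbits.

\subsection{Factors and nilsystems}
The factors $\HK_d(T)$ and $\W_d(T)$ are $T$-invariant and are unchanged when $T$ is replaced by $T^q$. The phases defining $\W_d(T)$ span a dense subspace of $L^2(\W_d(T))$. Such a phase satisfies $\phi(T^{qn}x)=e(P_x(n))$ with $P_x$ a real polynomial. For these facts see \cite[Section~2.2]{Liu}.

\begin{theorem}[{\cite[Theorem~2.8]{FK}, \cite{HKp,Lei05b}}]\label{t:finite}
The orders $d_j$ for integer averages are finite for pairwise independent polynomials in setting \textup{(C)}, and for distinct polynomials in setting \textup{(S)}.
\end{theorem}

A \emph{nilsystem bundle} is a countable disjoint union of systems $\Omega\times L/\Lambda$, with product measure and transformation $(\omega,y)\mapsto(\omega,\tau(\omega)y)$. Here $L/\Lambda$ is a nilmanifold, $\tau\colon\Omega\to L$ is measurable, and $\tau(\omega)$ acts ergodically.

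\begin{theorem}[{\cite[Theorem~1.2]{JM}}]\label{t:JM}
For $s\ge1$, the factor $\HK_s(T)$ of any system is an inverse limit of nilsystem bundles.
\end{theorem}

\begin{theorem}[Leibman \cite{Lei05a}]\label{t:leib}
Let $h(n)$ be a polynomial sequence in a connected, simply connected nilpotent Lie group $H$ with a lattice $\Lambda$.
\begin{enumerate}[(i)]
\item The sequence $h(n)\Lambda$ is equidistributed if and only if its image in the torus $H/[H,H]\Lambda$ is equidistributed.
\item For some $q$, along each residue class modulo $q$, the sequence $h(n)\Lambda$ is equidistributed on a closed orbit of a closed connected subgroup.
\end{enumerate}
\end{theorem}

We also use the following standard facts; see \cite{HK18} and \cite[Appendix~A]{GT}. An ergodic nilsystem on a connected nilmanifold is totally ergodic. If $(L/\Lambda,\tau)$ is ergodic and $L$ is generated by $L^\circ$ and $\tau$, then $\HK_d=L/L_{d+1}\Lambda$ for $d\ge1$, where $(L_k)$ is the lower central series. For $d\ge1$, the factor $\HK_d$ can be computed on ergodic components. Finally, rational subgroups have closed orbits through rational points, and rational polynomial sequences are periodic modulo the lattice.

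\subsection{Affine models}
A \emph{model} $(G,\Gamma,D)$ consists of a connected, simply connected nilpotent Lie group $G$, a lattice $\Gamma$, and a nilpotent derivation $D$ of the Lie algebra $\g$ such that $e^D$ preserves $\Gamma$. Put
\[
\hat\g=\R D\ltimes\g,\qquad \hat G=\exp\hat\g,\qquad \hat\Gamma=\Gamma\rtimes\exp(\Z D).
\]
The lattice $\hat\Gamma$ gives $\hat\g$ a rational structure. We identify $M=G/\Gamma$ with $G\hat\Gamma/\hat\Gamma$, so that $\exp Z$ acts on $M$ for each $Z\in D+\g$. Let $\g^{(1)}=\g$, and for $k\ge2$ let $\g^{(k)}$ be the $k$th term of the lower central series of $\hat\g$. We write $[v_1,\dots,v_r]=[v_1,[v_2,\dots,v_r]]$, with $[v_1]=v_1$.

An \emph{affine piece} is a system $\Omega\times M$ with transformation $(\omega,y)\mapsto(\omega,\exp(Z(\omega))y)$, where $Z\colon\Omega\to D+\g$ is measurable and each $\exp Z(\omega)$ is ergodic on $M$.

\begin{lemma}\label{l:affine}
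Let $\Omega\times L/\Lambda$ be as in the definition of a bundle, and let $q$ be divisible by the number of connected components of $L/\Lambda$. Then the $q$th power of this system is a countable disjoint union of affine pieces.
\end{lemma}
\begin{proof}
The translation $\tau(\omega)^q$ preserves each component $L^\circ z$ and is ergodic on it. Write $\tau(\omega)^q=a(\omega)\gamma(\omega)$ measurably, with $a(\omega)\in L^\circ$ and $\gamma(\omega)$ in the countable stabilizer of $z$. Partition $\Omega$ according to $\gamma(\omega)$. On each part the map is $gz\mapsto a(\omega)(\gamma g\gamma^{-1})z$. Take for $G$ the universal cover of $L^\circ$, for $\Gamma$ the stabilizer of $z$ in $G$, and for $e^D$ the lift of conjugation by $\gamma$.
\end{proof}

\subsection{Changes of variables}
\begin{lemma}\label{l:change}
Let $a,c_1,\dots,c_\ell\ne0$ and $b$ be real, with all $c_i$ equal in setting \textup{(S)}. Replacing $p_i(t)$ by $c_i(p_i(at+b)-p_i(b))$ does not change the degrees $\deg_j$ that occur in relations, or in weak relations, of a given arity.
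\end{lemma}
\begin{proof}
Let $P$ be the linear map with $P\be_i=\be_i/c_i$. Substitute $Px_k+p_i(b)\be_i$ for $x_k$ in $R_i$ or $Q_i$, and multiply $Q_i$ by $c_i^{-r}$. This operation is invertible.
\end{proof}

\section{Reduction to polynomial relations}\label{s:upper}
\subsection{The Lie algebra of an orbit}
Fix models $(G_i,\Gamma_i,D_i)$ for $1\le i\le\ell$, and let $B=(B_i)\in\prod_i(D_i+\g_i)$. The \emph{hull} of $B$ is the smallest rational affine subspace $\A=B+\fa$ containing $B$. Thus $\fa\subseteq\bigoplus_i\g_i$. If $B^0\in\A$ is rational and $(v^k)$ is a rational basis of $\fa$, then minimality gives
\begin{equation}\label{eq:theta}
B=B^0+\sum_k\theta_kv^k,\qquad 1,\theta_1,\theta_2,\dots\text{ linearly independent over }\Q.
\end{equation}
For $B'\in\A$, let $\h_{B'}$ be the Lie algebra generated by the vectors
\begin{equation}\label{eq:gen}
\bigl(p_i'(t)\,e^{p_i(t)\ad B_i'}v_i\bigr)_{i=1}^\ell,\qquad v\in\fa,\ t\in\R.
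\end{equation}

\begin{proposition}\label{p:orbit}
The algebra $\h=\h_{B'}$ is independent of $B'\in\A$ and is rational. The sequence $(\exp(p_i(n)B_i)\hat\Gamma_i)_i$ has a limit distribution on $\prod_iM_i$ that is invariant under $H=\exp\h$. If $(D_i)_i\in\A$, then along every arithmetic progression it is equidistributed on the $H$-orbit of the base point.
\end{proposition}
\begin{proof}
For $B',B''\in\A$, put $h(t)=(\exp(p_i(t)B_i'')\exp(-p_i(t)B_i'))_i$. Then $h(0)=1$ and
\begin{equation}\label{eq:logder}
h(t)^{-1}h'(t)=\bigl(p_i'(t)\,e^{p_i(t)\ad B_i'}(B_i''-B_i')\bigr)_i\in\h_{B'},
\end{equation}
so $h(t)\in\exp\h_{B'}$. The map $\Ad h(t)$ carries the generators \eqref{eq:gen} for $B'$ at time $t$ to those for $B''$. Hence $\h_{B''}\subseteq\h_{B'}$, and equality follows by symmetry. Taking $B'=B^0$ shows that $\h$ is rational.

Now take $B'=B^0$ and $B''=B$. Let $\eta\ne0$ be a rational functional on $\h$ vanishing on $[\h,\h]$. By \eqref{eq:theta} and \eqref{eq:logder},
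\[
\frac{d}{dt}\eta(\log h(t))=\sum_k\theta_k\,\eta\Bigl(\bigl(p_i'(t)e^{p_i(t)\ad B_i^0}v_i^k\bigr)_i\Bigr).
\]
The polynomials multiplying the $\theta_k$ are rational. They are not all zero, since $\eta$ cannot vanish on all generators of $\h$. Thus $\eta(\log h(t))$ has an irrational nonconstant coefficient. By Weyl's theorem and Theorem~\ref{t:leib}(i), $h(n)$ is equidistributed along every progression, modulo every lattice of rational points of $H$.

The sequence $z(n)=(\exp(p_i(n)B_i^0)\hat\Gamma_i)_i$ is periodic and consists of rational points, and our sequence is $h(n)z(n)$. On a residue class where $z(n)=z$, it is therefore equidistributed on $Hz$. If $B^0=(D_i)_i$, then $z(n)$ is always the base point.
\end{proof}

\subsection{Interpolation along return times}
In the next lemma $\Phi$ is arbitrary in all variables but one, and need not come from a measurable function on $X$.

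\begin{lemma}\label{l:interp}
Let $\mu(E)>0$, let $\Psi$ be a finite set of measurable real functions on $X$, and let $K\ge1$. There are a set $E'\subseteq E$ of positive measure, a finite set $S\ni0$ in $\Z^\ell$ with $T^{\bn}E'\subseteq E$ for $\bn\in S$, and polynomials $c_{\bn}(x,u)$ in $u\in\R^\ell$ with the following properties. They have degree at most $K$ in each variable, their coefficients are measurable in $x\in E'$, and $c_{\bn}(x,0)=1_{\bn=0}$. Moreover,
\begin{equation}\label{eq:interp}
\sum_{\bn\in S}c_{\bn}(x,u+s\be_i)\,\psi(T^{\bn}x)\,\Phi(\bn)
=\sum_{\bn\in S}c_{\bn}(x,u)\,\psi(T^{\bn}x)\,\Phi(\bn+s\be_i)
\end{equation}
for all $x\in E'$, $\psi\in\Psi$, $s\in\R$, $i\le\ell$, and every $\Phi\colon\Z^\ell\to\R$ that is a polynomial of degree at most $K$ in $n_i$.
\end{lemma}
\begin{proof}
For one transformation $T$ we prove the stronger identity
\begin{equation}\label{eq:interp1}
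\sum_{n\in S}c_n(x,u)\,\psi(T^nx)\,P(n)=\psi(x)P(u)\qquad(\psi\in\Psi,\ \deg P\le K).
\end{equation}
Put $w=(\psi)_{\psi\in\Psi}$, and call $n$ a return time of $x$ if $T^nx\in E$. By Poincar\'e recurrence, almost every $x\in E$ has the following property: for each return time $n_0$ there are return times $n\to\infty$ with $w(T^nx)\to w(T^{n_0}x)$.

Suppose that $\sum_{a\le K}n^a\langle\lambda_a,w(T^nx)\rangle=0$ for all return times $n$. Then every $\langle\lambda_a,w(T^{n_0}x)\rangle$ vanishes. Otherwise, take the largest $a$ for which this fails at some return time $n_0$, divide by $n^a$, and pass to the limit. By duality, for each $a\le K$ there are numbers $b_{n,a}$, supported on finitely many return times, with
\[
\sum_nb_{n,a}\,n^kw(T^nx)=1_{k=a}\,w(x)\qquad(0\le k\le K).
\]
We take $b_{n,0}=1_{n=0}$. On a set $E'$ of positive measure one finite set $S$ of return times suffices, and the solutions of least norm for $a\geq1$ are measurable in $x$. Then $c_n(x,u)=\sum_ab_{n,a}u^a$ satisfies \eqref{eq:interp1}.

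Now suppose that $E_1$ and $c'_{\bn'}$ have been found for $T_1,\dots,T_{\ell-1}$. Obtain $E'$ and $c''_n$ from \eqref{eq:interp1}, applied to $T_\ell$, the set $E_1$, and the coefficients in $u'$ of the functions $x\mapsto c'_{\bn'}(x,u')\psi(T^{\bn'}x)$. Put
\[
c_{(\bn',n)}(x,(u',u_\ell))=c''_n(x,u_\ell)\,c'_{\bn'}(T_\ell^nx,u').
\]
For $i<\ell$, identity \eqref{eq:interp} follows from the induction hypothesis at the points $T_\ell^nx\in E_1$. For $i=\ell$, by \eqref{eq:interp1} both sides equal $\sum_{\bn'}c'_{\bn'}(x,u')\psi(T^{\bn'}x)\Phi(\bn',u_\ell+s)$.
\end{proof}

\subsection{Upper bounds for the orders}
\begin{proposition}\label{p:upper}
The following hold for integer averages.
\begin{enumerate}[(i)]
\item In setting \textup{(C)}, let the $p_i$ be pairwise independent and $d\ge\rho_j^*$. Then $\HK_d(T_j)$ is characteristic at $j$.
\item If in addition $Q_j=0$ in every weak relation of arity at least two, then $\W_d(T_j)$ is characteristic at $j$.
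\item In setting \textup{(S)}, let the $p_i$ be distinct and $d\ge\rho_j$. Then $\HK_d(T_j)$ is characteristic at $j$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathcal F$ be the factor in question, and suppose that $\E(f_j\mid\mathcal F)=0$.

\smallskip\noindent\textbf{Step 1: reduction to affine pieces.}
The $L^2$ norm of the average is at most $\|f_i\|_2\prod_{k\ne i}\|f_k\|_\infty$ for each $i$, so we may approximate the functions in $L^2$ one at a time. By Theorems~\ref{t:finite} and~\ref{t:JM}, we may replace $f_i$ by its conditional expectation on a bundle factor $Y_i$ for $T_i$, restricted to finitely many parts of the bundle. In setting (S) we use one bundle for all $i$. The new $f_j$ is orthogonal to the $\mathcal F$-measurable functions on $Y_j$.

Choose $q$ so that Lemma~\ref{l:affine} applies to all these parts, and split the average into the classes $qn+b$. This replaces $T_i$, $f_i$ and $p_i$ by $T_i^q$, $T_i^{p_i(b)}f_i$ and $(p_i(qt+b)-p_i(b))/q$. By Lemma~\ref{l:change}, the hypotheses persist. We may thus assume that $f_i$ is supported on a $T_i$-invariant set $P_i$ and factors through a map from $P_i$ onto an affine piece $\Omega_i\times M_i$. In setting (S) the pieces coincide, since otherwise the average is zero.

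Let $\g'=\g_j^{(d+1)}$ in cases (i) and (iii), and $\g'=\g_j^{(d+1)}+[\g_j,\g_j]$ in case (ii). Put $G'=\exp\g'$. The $G'$-invariant functions on $\Omega_j\times M_j$ are $\mathcal F$-measurable. Indeed, for $d=0$ they depend only on $\omega$. For $d\ge1$ they live on a bundle of $d$-step nilsystems. In case (ii) the fibres of this bundle are tori on which $(e^{D_j}-1)^d=0$, so their characters satisfy $\Delta^{d+1}\phi=1$.

It follows that $f_j$ lies in the closed span of the functions $b(\omega)(v(cy)-v(y))$, with $b$ bounded, $v$ continuous and $c\in G'$. We may assume that $f_j$ has this form, and that each other $f_i$ has the form $b_i(\omega)v_i(y)$ with $v_i$ continuous.

For $x\in P_i$, write its image as $(\omega,g_i(x)\hat\Gamma_i)$ with $g_i(x)\in G_i$ measurable. Put
\[
Z_i(x)=Z_i(\omega),\qquad B_i(x)=\Ad(g_i(x))^{-1}Z_i(x).
\]
In setting (S) we use the same lift for all $i$. The point $T_i^nx$ has fibre coordinate $g_i(x)\exp(nB_i(x))\hat\Gamma_i$. For $x\in\bigcap_iP_i$, let $\A$, $\fa$ and $\h$ be associated with $B(x)$. Since $G'$ is normal in $G_j$, Proposition~\ref{p:orbit} shows that the average tends to zero at $x$ provided that $\h$ contains $\g'$, viewed inside the $j$th summand. By dominated convergence, it suffices to prove for almost every $x$ that
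\begin{equation}\label{eq:goal}
\chi_j(\g')=0\quad\text{for every functional }\chi=(\chi_i)_i\text{ vanishing on }\h.
\end{equation}

\smallskip\noindent\textbf{Step 2: generators.}
Let $\fa_j$ be the projection of $\fa$ to $\g_j$. We claim that $\fa_j+\g_j^{(2)}=\g_j$. Otherwise some nonzero rational functional $\eta$ on $\g_j$ vanishes on this sum. Extend it by $\eta(D_j)=0$. Then $\eta(Z_j)=\eta(B_j)=\eta(B_j^0)\in\Q$. For a suitable integer $k\geq1$, the function $g\hat\Gamma_j\mapsto e(k\eta(\log g))$ on $M_j$ is nonconstant and invariant under $\exp Z_j$. This contradicts ergodicity.

Hence $B_j$ and $\fa_j$ generate $\hat\g_j$. By the Leibniz rule, $\g_j^{(k)}$ is spanned by the brackets
\begin{equation}\label{eq:brackets}
[(\ad B_j)^{a_1}v_j^1,\dots,(\ad B_j)^{a_r}v_j^r],\qquad v^1,\dots,v^r\in\fa,\quad a_1,\dots,a_r\ge0,
\end{equation}
with $r+a_1+\dots+a_r\ge k$. Likewise, $[\g_j,\g_j]$ is spanned by those with $r\ge2$.

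\smallskip\noindent\textbf{Step 3: commuting transformations.}
There are countably many possible hulls, and $\h$ depends only on the hull. Fix one, $\A$, for which the set $E$ of points with hull $\A$ has positive measure. It suffices to prove \eqref{eq:goal} at one point of $E$. Apply Lemma~\ref{l:interp}, with $\Psi$ consisting of the matrix entries of the maps $\Ad(g_i)^{-1}$ and with $K=\max_i\dim\hat\g_i$. Fix $x\in E'$.

Let $v\in\fa$. By \eqref{eq:theta}, there is a $\Q$-linear map $\varphi\colon\R\to\R$ with $\varphi(1)=0$ and $\varphi(B(x))=v$, where $\varphi$ acts on coordinates in rational bases. Put $F_i(y)=\varphi(B_i(y))$ for $y\in P_i$. For $y\in E$ we have $F(y)\in\fa$, again by \eqref{eq:theta}.

For $y\in P_i$, the element $\gamma=g_i(T_i^ny)^{-1}\exp(nZ_i(y))g_i(y)$ lies in $\hat\Gamma_i$, and $B_i(T_i^ny)=\Ad(\gamma)B_i(y)$. As $\Ad\gamma$ is rational, it commutes with $\varphi$. Thus $F_i(T_i^ny)=\Ad(\gamma)F_i(y)$. Define $\tilde F_i=\Ad(g_i)F_i$ on $P_i$ and $\tilde F_i=0$ elsewhere. Then
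\[
\tilde F_i(T_i^ny)=e^{n\ad Z_i(y)}\tilde F_i(y)\qquad(y\in P_i),
\]
so $\Phi(\bn)=\tilde F_i(T^{\bn}x)$ is a polynomial in $n_i$ of degree at most $K$.

Consider the polynomial map $F^v(u)=\sum_{\bn\in S}c_{\bn}(x,u)F(T^{\bn}x)$ on $\R^\ell$. By \eqref{eq:interp},
\[
F^v_i(u+s\be_i)=\sum_{\bn\in S}c_{\bn}(x,u)\,e^{s\ad B_i(T^{\bn}x)}F_i(T^{\bn}x).
\]
Every $B(T^{\bn}x)$ here lies in $\A$, and every $F(T^{\bn}x)$ lies in $\fa$. Proposition~\ref{p:orbit} therefore gives
\[
\bigl(p_i'(t)F_i^v(u+p_i(t)\be_i)\bigr)_i\in\h\quad\text{for all }u,t,
\qquad\text{and}\qquad F_j^v(s\be_j)=e^{s\ad B_j(x)}v_j.
\]
Since $\h$ is a Lie algebra and $\chi(\h)=0$, the polynomials
\[
Q_i(x_1,\dots,x_r)=\chi_i\bigl([F_i^{v^1}(x_1),\dots,F_i^{v^r}(x_r)]\bigr)
\]
form a weak relation. Differentiate $Q_j$ at the origin $a_k$ times in the direction $\be_j$ of each variable $x_k$. The result is the value of $\chi_j$ on \eqref{eq:brackets}. It vanishes if $r+\sum a_k>\rho_j^*$, and in case (ii) also if $r\ge2$. By Step~2, this proves \eqref{eq:goal}.

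\smallskip\noindent\textbf{Step 4: one transformation.}
Now all models agree and $B_i=B$ for all $i$. Thus $\A$ is the diagonal copy of the hull $\A_0=B+\fa_0$ of $B$. Proper algebraic subsets of $G$ are null, and there are countably many rational affine subspaces. Hence, for almost every $x$, the set $\A_0$ contains the whole class $\Ad(G)Z(x)$ and is its rational affine hull. It is then invariant under $\Ad\Gamma$, and so under $\Ad G$. Therefore $\fa_0$ is an ideal of $\g$ containing $[B,\g]$, and Step~2 gives $\fa_0=\g$. Since $\h$ depends only on $\A$, the diagonal copy of $\g$ normalizes $\h$.

Put $\Theta(u)=\int_0^ue^{s\ad B}\,ds$. Integrating \eqref{eq:gen} shows that $(\Theta(p_i(t))v)_i\in\h$ for all $v\in\g$. Since
\[
\Theta(u+p_i(t))v=\Theta(u)v+\Theta(p_i(t))e^{u\ad B}v,
\]
the vector $(\Theta(u+p_i(t))v)_i$ is congruent modulo $\h$ to the diagonal vector $\Theta(u)v$. Setting $\chi_0=-\sum_{i\ge1}\chi_i$, we see that
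\[
R_i(x_1,\dots,x_r)=\chi_i\bigl([\Theta(x_1)v^1,\dots,\Theta(x_r)v^r]\bigr),\qquad0\le i\le\ell,
\]
is a relation. The derivative of $R_j$ of order $(a_1+1,\dots,a_r+1)$ at the origin is the value of $\chi_j$ on \eqref{eq:brackets}. It vanishes if $r+\sum a_k>\rho_j$, which proves \eqref{eq:goal}.
\end{proof}

\section{Degree bounds for relations}\label{s:deg}
\subsection{Square independent families}
\begin{lemma}\label{l:square}
In setting \textup{(C)}, a square independent family has no nonzero weak relation of arity at least two, and $\rho_j^*=\alpha_j$.
\end{lemma}
\begin{proof}
Take a nonzero weak relation with $r\ge2$. Let $Q_i^\circ$ be the homogeneous part of $Q_i$ of degree $\max_k\deg Q_k$. Then $\sum_ip_i'(t_1)\cdots p_i'(t_r)Q_i^\circ(\bx)=0$. Generic values of $\bx,t_3,\dots,t_r$ give a nontrivial linear dependence among the $p_i'(t_1)p_i'(t_2)$. Integrating contradicts square independence.

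Weak relations of arity one are exactly the tuples $Q_i=\partial_iR_i$ arising from \eqref{eq:arityone}, by differentiation and integration in $t$. Hence $\rho_j^*=\alpha_j$.
\end{proof}

\subsection{A bound independent of the degrees}
\begin{proposition}\label{p:free}
In setting \textup{(C)}, pairwise independent families satisfy $\rho_j^*\le s(\ell)$ for some $s(\ell)$ depending only on $\ell$.
\end{proposition}
\begin{proof}
We may take $j=\ell$. We first show that $Q_\ell=0$ if $r\ge\ell-1$. Let $E_{i,k}(t)$ be $p_i'(t)$ times the operator translating $x_k$ by $p_i(t)\be_i$. These operators commute, and the weak relation reads $\sum_i\prod_kE_{i,k}(t_k)Q_i=0$. For each $k<\ell$, we can combine instances of this identity so as to replace $E_{i,k}(t_k)$ by
\[
E_{k,k}(t')E_{i,k}(t)-E_{k,k}(t)E_{i,k}(t').
\]
This operator is zero for $i=k$. For $i=\ell$ it multiplies the top-degree part of a polynomial by $p_k'(t')p_\ell'(t)-p_k'(t)p_\ell'(t')$. By pairwise independence, it is injective for suitable $t,t'$. Only the term $i=\ell$ survives, and so $Q_\ell=0$.

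Fixing generic values of all but one of the pairs $(x_k,t_k)$ turns a weak relation into one of arity one. It thus suffices to bound $\deg_\ell Q_\ell$ in arity one. With $\xi_i=\partial_i$, the identity is $\sum_ip_i'(t)e^{p_i(t)\xi_i}Q_i=0$.

We define differential operators $L_k$ in $t$, with coefficients in $\C(t)[\xi_1,\dots,\xi_\ell]$, starting from $L_0=1$. For $1\le k<\ell$, write
\[
L_{k-1}(p_k'e^{p_k\xi_k})=e^{p_k\xi_k}\sum_\beta f_\beta(t)\xi^\beta,
\]
and let $V_k\subseteq\C(t)$ be the span of the $f_\beta$ over $\C$. Let $M_k$ be the monic operator over $\C(t)$ whose solution space is $V_k$. Put $L_k=e^{p_k\xi_k}M_ke^{-p_k\xi_k}L_{k-1}$. If $n_k$ is the total degree of $L_k$ in $\xi$ and $d/dt$, then
\[
n_k\le n_{k-1}+\binom{n_{k-1}+\ell}{\ell}.
\]
So $n_{\ell-1}$ is bounded in terms of $\ell$. The operator $L_{\ell-1}$ annihilates the terms with $i<\ell$. Hence $P(t,\xi)Q_\ell=0$, where $P=e^{-p_\ell\xi_\ell}L_{\ell-1}(p_\ell'e^{p_\ell\xi_\ell})$ has degree at most $n_{\ell-1}$ in $\xi$.

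Suppose that $P(t,\zeta)=0$ identically in $t$ for some $\zeta\in\C^\ell$. Set $\xi=\zeta$, and let $k\ge1$ be least such that $L_k$ annihilates $p_\ell'e^{p_\ell\zeta_\ell}$. Then $L_{k-1}(p_\ell'e^{p_\ell\zeta_\ell})$ is a nonzero rational multiple of $e^{p_\ell\zeta_\ell}$, and it lies in $e^{p_k\zeta_k}V_k$. This forces $p_\ell\zeta_\ell=p_k\zeta_k$, and so $\zeta_\ell=0$.

By the effective Nullstellensatz \cite{Kol}, $\xi_\ell^N$ lies in the ideal generated by the polynomials $P(t,\cdot)$, for an $N$ depending only on $\ell$ and the degree bound $n_{\ell-1}$. Therefore $\deg_\ell Q_\ell<N$, and we may take $s(\ell)=\ell N$.
\end{proof}

\subsection{The bound $\ell-1$}
In this subsection $x,y,t\in\R^r$. We write $p(t)=(p(t_1),\dots,p(t_r))$ and $t^\delta=(t_1^\delta,\dots,t_r^\delta)$.

\begin{lemma}\label{l:sl2}
Let $a$ range over a nonempty finite set of reals. Let $f_a(x,y)$ be nonzero homogeneous polynomials of degree $L$, of degree less than $m_a$ in $y$. If $M=\sum_am_a\le L+1$, then $\sum_af_a(x+ay,y)$ contains a monomial of $y$-degree less than $M$.
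\end{lemma}
\begin{proof}
The group $SL_2(\R)$ acts on the pair $(x,y)$, and the forms of degree $L$ split into irreducible summands. Each summand is isomorphic to the space of binary forms in $X,Y$ of degree $d=L-2\nu$, for some $\nu\ge0$. Here $X^{d-b}Y^b$ corresponds to a form of $y$-degree $\nu+b$, and $x\mapsto x+ay$ corresponds to $X\mapsto X+aY$.

Project to a summand in which some $f_a$ has a nonzero component $g_a$, and discard the indices with $g_a=0$. The $Y$-degree of $g_a$ is less than $m_a-\nu$. If one index remains we are done, since the substitution preserves the least $Y$-degree.

Otherwise $\sum(m_a-\nu)\le M-2\nu\le d+1$. Set $Y=1$ and write $g_a=P_a(d/dX)X^d$, with $P_a\ne0$ and $\deg P_a<m_a-\nu$. Then
\[
\sum_ag_a(X+a)=U(d/dX)X^d,\qquad U(s)=\sum_aP_a(s)e^{as}.
\]
The function $U$ is a nonzero solution of a monic linear differential equation of order $\sum(m_a-\nu)$. Its order of vanishing $b$ at $0$ is therefore less than this sum. So $b\le d$, the monomial $X^{d-b}Y^b$ occurs, and $\nu+b<M$.
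\end{proof}

For an integer $\kappa\ge1$, give each $x_k$ weight $\kappa$ and each $t_k$ weight $1$. Let $\ini_\kappa S$ be the part of highest weight of a polynomial $S(x,t)$.

\begin{proposition}\label{p:ell}
Let $p_1,\dots,p_n$ be distinct real polynomials of degree less than $\kappa$ with zero constant terms, one of which may be zero. Let $R_1,\dots,R_n$ be polynomials on $\R^r$ with $W=\max_i\deg R_i\ge n-1$. Then $S=\sum_iR_i(x+p_i(t))$ is nonzero, and every monomial of $\ini_\kappa S$ has $x$-degree at least $W-n+1$.
\end{proposition}
\begin{proof}
We use induction on $n$. The substitution $x\mapsto x-p_1(t)$ does not change $\ini_\kappa S$, so we may assume that $p_1=0$. The case $n=1$ is then clear.

For $n>1$, put $\delta=\max_i\deg p_i<\kappa$. Let $I_a$ be the set of $i$ for which $t^\delta$ has coefficient $a$ in $p_i$. At least two of these classes are nonempty. Put $n_a=|I_a|$, $W_a=\max_{i\in I_a}\deg R_i$, and
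\[
S_a(x,t)=\sum_{i\in I_a}R_i(x+p_i(t)-at^\delta),\qquad\text{so that}\qquad S=\sum_aS_a(x+at^\delta,t).
\]
Let $\Phi_a\le\delta W_a$ be the $\delta$-weight of $S_a$, and put $\Phi=\max_a\Phi_a$. Choose $c$ with $W_c=W$. The induction hypothesis for $S_c$, with $\delta$ in place of $\kappa$, gives $\Phi\ge\delta(W-n_c+1)$. Call $a$ \emph{leading} if $\Phi_a=\Phi$. Every leading $a$ satisfies
\begin{equation}\label{eq:Wa}
W_a\ge W-n_c+1.
\end{equation}
For $a\ne c$ this gives $W_a\ge n_a$. So the induction hypothesis applies to every leading class, and the monomials of $\ini_\delta S_a$ have $x$-degree at least $W_a-n_a+1$.

For leading $a$, write
\[
\ini_\delta S_a=\sum_{\beta\in\{0,\dots,\delta-1\}^r}t_1^{\beta_1}\cdots t_r^{\beta_r}f_{a,\beta}(x,t^\delta).
\]
Fix $\beta$ for which the set $J$ of leading $a$ with $f_{a,\beta}\ne0$ is nonempty. For $a\in J$, the polynomial $f_{a,\beta}(x,y)$ is homogeneous of degree $L=(\Phi-|\beta|)/\delta\le W_a$. Its $y$-degree is less than $m_a:=L-W_a+n_a\le n_a$. Take $a_0=c$ if $c\in J$, and any $a_0\in J$ otherwise. Using \eqref{eq:Wa} in the second case, we get
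\[
L+1-\sum_{a\in J}m_a\ \ge\ W_{a_0}+1-\sum_{a\in J}n_a\ \ge\ W-n+1\ \ge\ 0.
\]
By Lemma~\ref{l:sl2}, $\sum_{a\in J}f_{a,\beta}(x+ay,y)$ has a monomial of $x$-degree $k_0\ge W-n+1$. Different values of $\beta$ contribute different monomials to $S$. Hence $S$ has $\delta$-weight $\Phi$, attained by a monomial of $x$-degree $k_0$.

A monomial of $S$ of $x$-degree $k$ has $\kappa$-weight at most $\Phi+(\kappa-\delta)k$, with equality for the monomial just found. Thus all monomials of $\ini_\kappa S$ have $x$-degree at least $k_0$.
\end{proof}

Applying Proposition~\ref{p:ell} to $p_0,\dots,p_\ell$ shows that
\begin{equation}\label{eq:ell}
\deg R_i\le\ell-1\quad\text{for every relation among distinct polynomials in setting (S).}
\end{equation}

\section{Sharpness examples}\label{s:lower}
Let $\partial_{j,k}$ denote differentiation in the direction $\be_j$ of the variable $x_k$.

\begin{proposition}\label{p:lower}
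In either setting, suppose that a relation of arity $r$ satisfies $\partial_{j,1}^{a_1}\cdots\partial_{j,r}^{a_r}R_j\ne0$ with all $a_k\ge1$. Put $w=\sum a_k$. Then there are a system and bounded functions whose integer average does not tend to zero, although $\E(f_j\mid\HK_{w-1}(T_j))=0$. If $r\ge2$, then also $\E(f_j\mid\W_s(T_j))=0$ for all $s$. In setting \textup{(S)} the system can be taken to be a totally ergodic nilsystem.
\end{proposition}
\begin{proof}
\textbf{The system.} Relations are defined by rational linear equations, so we may assume that the $R_i$ have integer coefficients. Let $U$ be the dual of the space of polynomials on $\R^m$ of degree at most $\max_i\deg R_i$. Equip it with the lattice dual to the integer polynomials. It is spanned by the evaluations $\delta_x$. Each $R_i$ is a functional on $U^{\otimes r}$ with integer values on integer points.

Let $\g$ be the associative algebra of matrices $(A_{ab})_{0\le a<b\le r}$ with $A_{ab}\in U^{\otimes(b-a)}$, where entries are multiplied by the tensor product. Let $G=1+\g$, and let $\Gamma$ consist of its integer points. The maps $\delta_x\mapsto\delta_{x+\be_i}$ induce commuting unipotent automorphisms $\sigma_i=e^{D_i}$ of $\g$ and of $G$, which preserve $\Gamma$. We take $X=G/\Gamma$ with Haar measure and $T_i(g\Gamma)=\sigma_i(g)\Gamma$.

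\smallskip\noindent\textbf{The correlation.}
Let $C\le G$ be the central subgroup supported on the corner $(0,r)$. Put $\chi_i(1+A)=\langle A_{0r},R_i\rangle$. Then $\chi_i(\Gamma)\subseteq\Z$, and $\chi_i(gc)=\chi_i(g)+\chi_i(c)$ for $c\in C$. Define $\chi=\sum_{i=0}^\ell\chi_i$ on $G^{\ell+1}$.

Let $\mathfrak b\subseteq\g^{\ell+1}$ be the associative algebra generated by the tuples $(\sigma_i^{p_i(n)}A)_{i=0}^\ell$, for $A\in\g$ and $n\in\Z$. The corner entries of its elements are linear combinations of the tuples
\[
\bigl(\delta_{x_1+p_i(n_1)\be_i}\otimes\dots\otimes\delta_{x_r+p_i(n_r)\be_i}\bigr)_{i=0}^\ell.
\]
By \eqref{eq:rel}, $\chi$ vanishes on the rational subgroup $L=1+\mathfrak b$. It is therefore a homomorphism on $LC^{\ell+1}$.

The image of $L$ in $(G/C)^{\ell+1}$ is rational, so its orbit in $(G/C\Gamma)^{\ell+1}$ is a closed submanifold. Hence there is an open neighbourhood $O$ of the identity of $G/C$ with two properties: it injects into $G/C\Gamma$, and each $g\in L\Gamma^{\ell+1}$ with image in $O^{\ell+1}$ lies in $LC^{\ell+1}$. For such a $g=h\gamma$, with $h\in L$ and $\gamma\in\Gamma^{\ell+1}$, we have $\gamma\in LC^{\ell+1}$ and $\chi(g)=\chi(\gamma)\in\Z$.

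Take a nonzero $\psi\in C_c(O)$ with $\psi\ge0$. Define $f_i(g\Gamma)=\psi(gC)e(\chi_i(g))$ when $gC\in O$, and $f_i=0$ at points with no such representative. These functions are well defined and continuous, and they have the same modulus. Since $(\sigma_i^{p_i(n)}g)_i\in L$ for all $g$ and $n$,
\[
f_0\prod_{i=1}^\ell T_i^{p_i(n)}f_i=|f_0|\prod_{i=1}^\ell T_i^{p_i(n)}|f_0|.
\]
By the polynomial multiple recurrence theorem \cite{BL}, the averages of the integrals of these functions have positive lower limit.

\smallskip\noindent\textbf{Orthogonality.}
Apply Proposition~\ref{p:orbit} to the single model $(G,\Gamma,D_j)$, the polynomial $t$, and $B=\Ad(g)^{-1}D_j$. For almost every $g$, the hull of $B$ contains $\Ad(G)D_j$, as in Step~4 above. It follows that $\h$ is $D_j$-invariant and contains $D_j\g$ and $B-D_j$. It also follows that the $T_j$-ergodic component of $g\Gamma$ is $gH\Gamma/\Gamma$. Left translation by $g$ identifies this component with the totally ergodic nilsystem $(H/(H\cap\Gamma),\exp B)$.

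Let $A_k$ have the single nonzero entry $\delta_{x_k}$, in position $(k-1,k)$. Since $a_k\ge1$, we have $D_j^{a_k}A_k\in\h^{(a_k)}$. Hence
\[
z=[D_j^{a_1}A_1,\dots,D_j^{a_r}A_r]\in\h^{(w)},
\]
and $z\in[\h,\h]$ if $r\ge2$. The matrix $z$ is supported on the corner, and
\[
f_j(\exp(sz)y)=e(s\lambda)f_j(y),\qquad\lambda=\partial_{j,1}^{a_1}\cdots\partial_{j,r}^{a_r}R_j(\bx).
\]
Choose $\bx$ with $\lambda\ne0$. On almost every component, $f_j$ is then orthogonal to the functions invariant under $\exp\h^{(w)}$. This gives $\E(f_j\mid\HK_{w-1}(T_j))=0$; for $w=1$ we use the total ergodicity of the components.

Let $r\ge2$, and let $\phi$ be a phase with $\phi(T_j^{qn}x)=e(P_x(n))$. Apply Theorem~\ref{t:leib}(ii) to the joint orbit $(\exp(qnB)\hat\Gamma,P_x(n))$ in $H/(H\cap\Gamma)\times\R/\Z$. The first coordinate is equidistributed along every progression, so each resulting subgroup of $H\times\R$ projects onto $H$. Its commutator subgroup is $[H,H]\times\{0\}$, which contains $(\exp(sz),0)$. Thus $f_j\overline\phi$ has mean zero along almost every $T_j^q$-orbit, and $\int f_j\overline\phi\,d\mu=0$. This proves $\E(f_j\mid\W_s(T_j))=0$.

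In setting (S), restrict to a typical ergodic component on which the limiting correlation is positive.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{C} and~\ref{D} over the integers]
Take a relation with $\deg_jR_j=w\ge1$, and a nonzero derivative $\partial_{j,1}^{a_1}\cdots\partial_{j,r}^{a_r}R_j$ of total order $w$. If some $a_k=0$, set $t_k=0$ and give $x_k$ a generic value, which lowers the arity. So we may assume that all $a_k\geq1$, and Proposition~\ref{p:lower} gives $d_j\ge w$. Hence $d_j\ge\rho_j$ in both settings. The upper bounds follow from Propositions~\ref{p:upper} and~\ref{p:free} and from \eqref{eq:ell}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A} over the integers]
A square independent family is pairwise independent. By Lemma~\ref{l:square} and Proposition~\ref{p:upper}(ii), $\W_{\alpha_j}(T_j)$ is characteristic at $j$. By Theorem~\ref{C}, $d_j=\alpha_j\le s(\ell)$. Since $\W_d\subseteq\HK_d$, this proves (ii) and the assertions about orders.

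Conversely, suppose that $\sum_ic_ip_i(t)p_i(u)=0$ with $c_j\ne0$. Choose $t_0$ with all $\mu_i=p_i(t_0)$ nonzero, and let $\lambda$ be the linear form with $\lambda(\be_i)=1/\mu_i$. A similar rescaling is used by Altman \cite{Alt}. Put $R_0=0$ and $R_i=c_i\mu_i^2\lambda(x_1)\lambda(x_2)$. Then
\[
\sum_iR_i(\bx\oplus_i\bt)=\sum_ic_i\bigl(p_i(t_0)\lambda(x_1)+p_i(t_1)\bigr)\bigl(p_i(t_0)\lambda(x_2)+p_i(t_2)\bigr)=0,
\]
and $\partial_{j,1}\partial_{j,2}R_j=c_j$. By Proposition~\ref{p:lower}, no $\W_s(T_j)$ is characteristic at $j$.
\end{proof}

\section{Averages over the primes}\label{s:primes}
We use the comparison result of Frantzikinakis, Host and Kra \cite[Proposition~3.6]{FHK}. Let $W$ be the product of the primes below $w$. The result implies that the limit of the prime average in \eqref{eq:av} is the limit, as $w\to\infty$, of the mean over reduced residues $b$ modulo $W$ of the limits along $Wn+b$. In particular, if the averages along all arithmetic progressions have the same $L^2$ limit, then the prime average has this limit too; compare \cite[Lemma~6.2]{Liu}.

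For the upper bounds, apply Proposition~\ref{p:upper} to the polynomials $p_i(at+b)-p_i(b)$ and the functions $T_i^{p_i(b)}f_i$. By Lemma~\ref{l:change}, the hypotheses are unchanged. So the limit is zero along every progression, and hence along the primes.

For the lower bounds, consider the system of Proposition~\ref{p:lower}. For almost every $g$, the hull of $(\Ad(g)^{-1}D_i)_i$ contains $(D_i)_i$. By the last assertion of Proposition~\ref{p:orbit}, the averages at $g\Gamma$ have the same limit along every progression. The integer and prime limits therefore agree, also on almost every ergodic component in setting (S). This completes the proofs of Theorems~\ref{A}, \ref{C} and~\ref{D}.

\section{Three polynomials and a counterexample}\label{s:ex}
\subsection{Proof of Corollary~\ref{B}}
A pairwise independent triple is square independent, so we have to compute $\alpha_1,\alpha_2,\alpha_3$. Let $\mathcal O=\R[[\xi_1,\xi_2,\xi_3]]$ act on polynomials by $\xi_i=\partial_i$. Let $M$ be the $\mathcal O$-module with generators $u_1,u_2,u_3$, subject to the vanishing of each coefficient in $t$ of
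\begin{equation}\label{eq:module}
\sum_iu_i\,p_i'(t)\,e^{p_i(t)\xi_i}.
\end{equation}
Weak relations of arity one are the homomorphisms from $M$ to the polynomials. These separate the points of $M$, since a functional $\eta$ on a finite-dimensional quotient gives the homomorphism $v\mapsto\eta(e^{x\cdot\xi}v)$. Hence $\alpha_j$ is the least $d$ with $\xi_j^du_j=0$.

If $\dim V=3$, then $M=0$ by Nakayama's lemma, which gives (i). Otherwise $\sum\lambda_ip_i=0$ with all $\lambda_i\ne0$, and each $u_i$ generates $M$. Thus $M$ is a quotient ring $A$ of $\mathcal O$, in which the $u_i$ are units. A choice of $\xi_i$ in the maximal ideal of a local Artin algebra defines a homomorphism from $A$ exactly when \eqref{eq:module} vanishes for some units $u_i$ of that algebra. In particular, the tangent space of $A$ consists of the vectors $(\mu_i)$ with $\sum\lambda_i\mu_ip_i^2\in V$.

Write $V=\spn\{q,\tilde q\}$ with $\deg q<\deg\tilde q$. The $p_i^2$ form a basis of $\spn\{q^2,q\tilde q,\tilde q^2\}$. By comparing degrees, only multiples of $q^2$ in this span can lie in $V$. If $q^2\notin V$, then the tangent space is zero and $A=\R$, which gives (ii).

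If $V=\spn\{q,q^2\}$, we may replace $q$ by $t$ without changing \eqref{eq:arityone}. In case (iii), Lemma~\ref{l:change} reduces the family to $t,t^2,t^2+t$, whose orders are $4,2,2$ by \cite[Theorem~B]{Liu}.

In case (iv), Lemma~\ref{l:change} reduces it to $p_i=t^2+2b_it$, with distinct $b_i$ and $\sum b_i=0$. For $\lambda_i=\prod_{k\ne i}(b_i-b_k)^{-1}$, we have
\[
\sum_i\lambda_ib_i^n=0,\,0,\,1,\,0,\,\tfrac12\textstyle\sum_ib_i^2\qquad\text{for }n=0,1,2,3,4.
\]
The tangent space is spanned by $(1,1,1)$. So $A$ is a quotient of $\R[[\epsilon]]$ with $\xi_i=\epsilon+m_i\epsilon^2$, and we must show that $\epsilon^3\ne0=\epsilon^4$ in $A$. Multiplying \eqref{eq:module} by $e^{-\epsilon t^2}/2$ gives the equation
\[
\sum_iu_i(t+b_i)\exp(2b_i\xi_it+m_i\epsilon^2t^2)=0.
\]
Its coefficients of $1,t,t^2,t^3$ give $\sum u_ib_i=0$, then $\sum u_i+O(\epsilon)=0$, and then
\[
\epsilon^2\Bigl(\sum u_i(3b_im_i+2b_i^3)+O(\epsilon)\Bigr)=0,\qquad
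\epsilon^2\Bigl(\sum u_i(m_i+2b_i^2)+O(\epsilon)\Bigr)=0.
\]
Remove the factors $\epsilon^2$ and set $\epsilon=0$. The nonzero solutions have $u$ proportional to $\lambda$ and $m_i=-2b_i^2+c$. We normalize $u=\lambda$, and arrange $c=0$ by changing $\epsilon$. The four equations have independent differentials at this solution, so it lifts to $\R[[\epsilon]]$.

For any solution with these initial values, the coefficient of $t^4$ is $-\frac83\epsilon^3\sum\lambda_ib_i^3+O(\epsilon^4)=O(\epsilon^4)$, and all later coefficients are $O(\epsilon^4)$. The coefficient of $t^5$ is
\[
\bigl(\tfrac23-4+2\bigr)\epsilon^4\sum\lambda_ib_i^4+O(\epsilon^5),
\]
whose leading term is nonzero. So there is a solution modulo $\epsilon^4$ and none modulo $\epsilon^5$. This proves (iv).\qed

\subsection{Proof of Theorem~\ref{E}}
We work in setting (S). Put $q_k=kt+2k^2t^2+(5k-2k^3)t^3$ and $(\lambda_{-2},\dots,\lambda_2)=(1,-4,6,-4,1)$. Together with $p_0=0$, the family consists of the polynomials $kt$ and $t^{25}+q_k$ for $|k|\le2$. The sum $\sum\lambda_kk^a$ is $0$ for $a\le3$ and $24$ for $a=4$. Direct expansion gives
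\begin{gather}
\sum\lambda_kq_k=0,\qquad\sum\lambda_kq_k(t)q_k(u)=-48\,tu(t-u)^2,\label{eq:q2}\\
\sum\lambda_kq_k(t)^3=144t^4-480t^6+1296t^8.\label{eq:q3}
\end{gather}

\smallskip\noindent\textbf{Host--Kra complexity.}
Let $R(x_1,x_2)=x_1x_2(x_1-x_2)^2$. Then
\[
2\sum_k\lambda_kR(x_1+kt_1,x_2+kt_2)+\sum_k\lambda_k\prod_{a=1}^2\bigl(x_a+t_a^{25}+q_k(t_a)\bigr)=0,
\]
since the two terms equal $48R(t_1,t_2)$ and $-48R(t_1,t_2)$. This is a relation of arity two and degree four. By Theorem~\ref{D}, the Host--Kra complexity is at least $4$.

\smallskip\noindent\textbf{Weyl complexity.}
The identity $\sum\lambda_k(x+kt)^3=0$ is a relation of arity one and degree three. We show that there is none of higher degree. A relation of arity one has the form $S_1(x,t)+S_2(x+t^{25},t)=0$, where
\[
S_1=\sum_kF_k(x+kt),\qquad S_2=\sum_kH_k(x+q_k(t)).
\]
By \eqref{eq:ell}, all $F_k$ and $H_k$ have degree at most $8$. So $S_1$ and $S_2$ have degree at most $8$ and $24$ in $t$, respectively. If $S_2$ depended on $x$, then $S_2(t^{25},t)$ would have degree at least $25$, which is impossible. Hence $S_2=s(t)$ and $S_1=-s(t)$ for some polynomial $s$.

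Put $W=\max_k\deg H_k$. If $W\ge2$, the coefficients of $x^W$ and $x^{W-1}$ in $S_2$ vanish. The vector of coefficients of $x^W$ in the $H_k$ is then orthogonal to the vectors $1,k,k^2,k^3$, and so is a multiple of $\lambda$. By \eqref{eq:q2}, the choice $H_k=\lambda_kx^2$ gives $S_2=0$, and the choice $H_k=\lambda_kx^3$ gives the polynomial \eqref{eq:q3}. Subtracting multiples of these two choices, we find that $\deg s\le3$ if $W\le2$, and $\deg s=8$ if $W=3$. If $W\ge4$, differentiating $W-3$ times in $x$ would give an instance with $W=3$ and $s=0$. So $W\le3$, and $\deg s\ne4$.

Let $F_{k,a}$ be the coefficient of $x^a$ in $F_k$. The homogeneous part of degree $a$ of $S_1=-s(t)$ gives $\sum_kF_{k,a}k^b=0$ for all $b<a$. For $a\ge5$, the Vandermonde determinant forces $F_{k,a}=0$. Thus $\deg s\le4$, and hence $\deg s\le3$. It follows that $\sum_kF_{k,4}k^b=0$ also for $b=4$, and so $F_{k,4}=0$. Every relation of arity one therefore has degree at most three. By \cite[Theorem~1.18]{Ku23}, the Weyl complexity is $3$.\qed

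\end{document}
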